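\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\newtheorem{Teo}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\ii}{\mathrm i}
\newcommand{\pa}{\partial}
\newcommand{\be}{\mathbf e}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fs}{\mathfrak s}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\jap}[1]{\langle #1\rangle}

\begin{document}
\title{Almost Global Stability of Gravity Stokes Waves in Three Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

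\begin{abstract}
We prove an almost global existence and stability theorem for the three-dimensional pure gravity water waves equations in finite depth, on flat tori. For almost every depth, amplitude and period lattice, a spectrally stable Stokes wave has the following property. For every $N$, every perturbation of size $\delta$ in a sufficiently high Sobolev space generates a solution which exists, and stays $O(\delta)$-close to the translates of the wave, for a time $\delta^{-N}$. No symmetry or genericity is required of the perturbation, and the wave need not be small. We also show that the spectrally stable waves have asymptotically full measure at small amplitude. The main step is a non-resonance theorem of all orders for the frequencies of the linearized equation. This property is false at the flat surface and is created by the wave.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

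Periodic water waves do not disperse, and their long time behavior is governed by resonances. For three-dimensional fluids little is known about it. Feola, Montalto and Terracina \cite{FMT} constructed linearly stable, time quasi-periodic traveling gravity waves on generic flat tori. They suggested that global solutions of this kind might give access to a harder question: the long time dynamics of \emph{open sets} of initial data.

In this paper we answer that question, on all polynomial time scales, near the traveling waves with one frequency. These are the classical Stokes waves. Their nonlinear stability cannot be deduced from the conservation of energy and momentum, since without surface tension the second variation has infinitely many directions of each sign. The Cauchy theory alone controls a perturbation of size $\delta$ for a time of order $\log(1/\delta)$. Informally, our result is the following.

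\begin{Teo}[Almost global stability of Stokes waves]
For almost every Stokes wave in finite depth and almost every two-dimensional period lattice, spectral stability implies nonlinear orbital stability for times $\delta^{-N}$, for every $N$, under all sufficiently regular three-dimensional periodic perturbations of size $\delta$. Most Stokes waves of small amplitude are spectrally stable.
\end{Teo}

To our knowledge this is the first almost global existence theorem for periodic water waves in three dimensions.

The background wave is essential to the proof. At the flat surface the frequencies are $\Omega(j)=\sqrt{|j|\tanh(h|j|)}$. They satisfy $\Omega(j)=\Omega(-j)$, and $2\Omega(j)-\Omega(4j)$ is exponentially small in $|j|$, whatever the depth and the lattice. These resonances carry non-zero momentum, and they obstruct the normal form of the transport term, which is stronger than the dispersion. We prove that almost every Stokes wave removes all such resonances, at all orders and with polynomial lower bounds.

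\subsection{Formulation of the problem and main results}

We normalize gravity to $1$ and the wave vector of the Stokes wave to $\be=(1,0)$. A lattice having $\be$ as a primitive vector has the form
\[
\Gamma^*=\{An:\ n\in\Z^2\},\qquad An=(n_1+pn_2,\,qn_2),\qquad p\in\R,\ q>0 .
\]
Let $\T^2_\Gamma$ be the torus with dual lattice $\Gamma^*$. The fluid occupies the region $-h<z<\eta(t,x)$, $x\in\T^2_\Gamma$. Let $\psi$ be the trace of the velocity potential on the surface, and let $G(\eta)$ be the Dirichlet--Neumann operator. The equations for $u=(\eta,\psi)$ are
\begin{equation}\label{WW}
\pa_tu=X(u):=\Big(G(\eta)\psi,\ -\eta-\tfrac12|\nabla\psi|^2+\tfrac12(1+|\nabla\eta|^2)B^2\Big),
\end{equation}
where
\[
B=\frac{G(\eta)\psi+\nabla\eta\cdot\nabla\psi}{1+|\nabla\eta|^2},\qquad V=\nabla\psi-B\nabla\eta .
\]
They are reversible: $X\circ S=-S\circ X$, with $S(\eta,\psi)(x)=(\eta(-x),-\psi(-x))$.

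A \emph{Stokes wave} of speed $c_*$ is a smooth $2\pi$-periodic function $U=(\eta,\psi)(x_1)$, with $\eta>-h$ of zero mean and $SU=U$, such that
\[
X(U)+c_*\pa_1U\in\R\,(0,1),\qquad W:=V_1-c_*\neq0,\qquad \fa:=1+W\pa_1B>0 .
\]
The last two conditions say that the surface has no stagnation point and that the Taylor sign condition holds. For $h>0$ and $|a|<a_0(h)$ there is the classical \emph{local family}, analytic in $(a,h,x_1)$ (see \cite{St,BMV}):
\begin{equation}\label{stokes}
\begin{gathered}
\eta=a\cos x_1+a^2\eta_2\cos2x_1+O(a^3),\qquad \psi=ac^{-1}\sin x_1+a^2\psi_2\sin 2x_1+O(a^3),\\
c_*=c+a^2c_2+O(a^3),\qquad c=\sqrt{\tanh h},\qquad c_2=\frac{9-10c^4+9c^8}{16c^7}.
\end{gathered}
\end{equation}

\begin{defn}
An \emph{analytic family of Stokes waves} is a connected real analytic surface $\cS$ together with Stokes waves $(h,c_*,U)$ depending analytically on $(\varsigma,x_1)\in\cS\times\R$. We require that an open subset of $\cS$ be a neighborhood of some point $(0,h_0)$ of the local family.
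\end{defn}

The local family is an example, and so is any analytic continuation of it to large amplitudes. Our parameters are $\theta=(\varsigma,p,q)\in\Theta:=\cS\times\R\times(0,\infty)$. We call $\theta$ \emph{spectrally stable} if the operator
\[
L:=dX(U)+c_*\pa_1
\]
has no eigenvalue with positive real part on $C^\infty(\T^2_\Gamma;\mathbb C^2)$. We denote by $\|\cdot\|_s$ the $H^s$ norm.

\begin{thm}[Almost global stability]\label{main}
Let $\cS$ be an analytic family of Stokes waves. For almost every spectrally stable $\theta\in\Theta$ the following holds. For every $N$ there is $s_N$, and for every $s\ge s_N$ there are $\delta_0,C>0$, such that if
\[
\|u_0-U\|_s\le\delta\le\delta_0,
\]
then the solution of \eqref{WW} with $u(0)=u_0$ exists for $|t|\le\delta^{-N}$ and
\[
\sup_{|t|\le\delta^{-N}}\ \inf_{y,b\in\R}\ \big\|u(t,\cdot+y\be)+(0,b)-U\big\|_{s-\frac12}\le C\delta .
\]
\end{thm}

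\begin{thm}[Spectral stability of most small waves]\label{most}
For the local family, and for any compact set $\mathcal K$ of values of $(h,p,q)$, the measure of the set of $(h,p,q)\in\mathcal K$ such that $(a,h,p,q)$ is not spectrally stable tends to $0$ as $a\to0$.
\end{thm}

We add some comments.

\smallskip
$\bullet$ By Theorem \ref{most} and the theorems of Fubini and Fatou, for almost every depth and lattice Theorem \ref{main} applies to waves of arbitrarily small amplitude.

$\bullet$ The same wave works for all $N$. The perturbation is arbitrary, and may change the mass, the momentum and the energy. The loss of half a derivative comes only from passing from $\psi$ to the good unknown of Alinhac and back.

$\bullet$ The action of each normal mode is also almost conserved, see \eqref{actions}. Thus a three-dimensional perturbation remains three-dimensional.

$\bullet$ We do not treat infinite depth, the waves of \cite{FMT} with several frequencies, or a full neighborhood of the flat surface. We also do not determine which large waves are spectrally stable.

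\medskip\noindent\textbf{Related literature.}
\emph{2D water waves.} With surface tension, almost global existence near the flat surface is due to Berti--Delort \cite{BD} for even data and to Berti--Maspero--Murgante \cite{BMM} in general. For pure gravity in deep water, Berti--Feola--Pusateri \cite{BFP} proved the lifespan $\varepsilon^{-3}$ for data of size $\varepsilon$. The preprint of He--Xiao--Cao \cite{HXC} obtains $\varepsilon^{-5}$ under a non-resonance condition on the data. It also obtains $\varepsilon^{-N}$ on open sets, depending on $N$, near special small profiles.

\emph{3D water waves.} With surface tension, Ionescu--Pusateri \cite{IoP} proved the lifespan $\varepsilon^{-5/3+}$, and Feola--Montalto--Murgante \cite{FMM} improved it to $\varepsilon^{-2}$. Zheng \cite{Zh} treats pure gravity on large tori. Global pure gravity solutions were constructed by Iooss--Plotnikov \cite{IP} and in \cite{FMT}. For a different model, forced rotating fluids, Feola--Franzoi--Montalto \cite{FFM} study the long time dynamics near traveling waves.

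\emph{Stokes waves.} There is an extensive theory of their instabilities, see for instance \cite{BrM,BMV,CNS,BMR} for the spectral problem and \cite{ChS} for the nonlinear one. These instabilities require suitable wave vectors. Theorem \ref{most} says that at small amplitude most lattices contain none of them.

\subsection{Scheme of the proof}

\emph{(i) Spectral analysis.} In Sections \ref{sec:red}--\ref{sec:spec} we diagonalize $L$. Its large frequencies have an expansion $mj_1+\sum_{k\ge1}F_k(j)$, with $F_k$ homogeneous of degree $1-k/2$. The reduction follows the scheme of \cite{IP,BBHM,FMT}.

\emph{(ii) Non-degeneracy.} In Section \ref{sec:nondeg} we use the classical shift of order $a^2$ of the frequencies (compare \cite{LHP}) to prove two independence statements. The first concerns finitely many frequencies, and rests on an exact factorization of the three-wave resonances at complex depth. The second concerns finitely many derivatives of the functions $F_k$, and rests on the shallow water singularity of the shift.

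\emph{(iii) Non-resonance.} The usual compactness argument of degenerate KAM theory \cite{Ru,BBHM} gives no information when several large frequencies almost cancel. In Section \ref{sec:meas} we add a circle of directions at infinity to the lattice, and regard a small divisor as a finitely supported distribution on the resulting space. After normalization, a sequence of bad divisors converges to a non-zero distribution, which is excluded by (ii). Steps (ii) and (iii) are the main new points.

\emph{(iv) Modified energy.} In Section \ref{sec:NF} we repeat the reduction along the perturbed solution. As in \cite{FMT}, this is possible in two space dimensions because the dispersion is sublinear. It gives an energy whose time derivative is smoothing, up to terms of high degree. We then remove the smoothing terms by a normal form, in which the resonant terms vanish by reversibility, as in \cite{BD}.

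\section{Functional setting}

\subsection{Classical facts}
We write $D=-\ii\nabla$ and $G_\xi=|\xi|\tanh(h|\xi|)$. In what follows $h+\eta$ is always bounded below by a positive constant. We use the following standard results. Several are usually written on $\R^d$, and hold on tori with the same proofs.

\smallskip
(F1) \cite{La,CS} After pulling back to the standard torus, $G$ is an analytic function of $(\eta,h,p,q)$, for $\eta\in H^s$ and $s\ge4$, with values in $\mathcal L(H^\sigma,H^{\sigma-1})$, $1\le\sigma\le s$. Hence $X:H^s\to H^{s-1}$ is analytic. With $G_0=G(0)$,
\begin{equation}\label{Gexp}
G(\eta)=G_0+(D\cdot\eta D-G_0\eta G_0)-\tfrac12\big(|D|^2\eta^2G_0+G_0\eta^2|D|^2-2G_0\eta G_0\eta G_0\big)+O(\eta^3).
\end{equation}

(F2) \cite{La} There is $s_*$ such that $\|dX(u)f\|_\sigma\lesssim_\sigma\|f\|_{\sigma+s_*}+\|u\|_{\sigma+s_*}\|f\|_{s_*}$ for all $\sigma\ge0$ and $u$ bounded in $H^{s_*}$. Moreover
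\[
\begin{pmatrix}1&0\\-B&1\end{pmatrix}dX(u)\begin{pmatrix}1&0\\B&1\end{pmatrix}
=\begin{pmatrix}-\operatorname{div}(V\,\cdot)&G(\eta)\\-1-V\cdot\nabla B&-V\cdot\nabla\end{pmatrix}.
\]

(F3) \cite{AM} For smooth $\eta$, $G(\eta)$ is a classical pseudo-differential operator with principal symbol $\lambda=((1+|\nabla\eta|^2)|\xi|^2-(\nabla\eta\cdot\xi)^2)^{1/2}$. Each homogeneous component is an analytic function of $\xi\ne0$ and of finitely many derivatives of $\eta$. Given $\sigma$ and $\rho$, the remainder after the components of degree $>-\rho$ maps $H^\sigma$ to $H^{\sigma+\rho}$, uniformly for $\eta$ bounded in a sufficiently high Sobolev space. (The uniformity is seen by comparing the harmonic extension of each $e^{\ii j\cdot x}$ with its boundary layer expansion.) By (F2), $dX(u)$ has a similar expansion.

(F4) \cite{ABZ,La,dP} Smooth data with positive Taylor coefficient generate a smooth solution. It continues as long as a fixed Sobolev norm stays bounded and $h+\eta$ and the Taylor coefficient stay bounded below. Solutions are unique in $H^s$ for large $s$.

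(F5) \cite{Me} Let $f,g$ be finite sums of homogeneous symbols, of orders $\mu,\mu'$ and of class $C^r$ in $x$. The paradifferential operator $T_f$ has order $\mu$ on all Sobolev spaces. The symbolic expansions of $T_fT_g$ and $T_f^*$ hold up to operators of orders $\mu+\mu'-r$ and $\mu-r$. All norms are bounded by seminorms of the symbols, and G\aa rding's inequality holds.

\smallskip
The next lemma is a version, with smooth dependence, of the paralinearization of \cite{AM}. We prove it by Meyer's telescoping argument.

\begin{lemma}[Paralinearization]\label{para}
Given $\rho$ and $k$, let $\ell(w)$ be the sum of the components of degree $>-\rho-3$ of the symbol of $dX(U+w)$. There is $s_0$ such that, for every $\sigma\ge s_0$, the map
\[
R(w)=X(U+w)-X(U)-T_{\ell(w)}w
\]
is of class $C^k$ from a neighborhood of $0$ in $H^\sigma$ to $H^{\sigma+\rho}$.
\end{lemma}

\begin{proof}
Split $w=\sum_iw_i$ into dyadic Fourier blocks, and put $v_i^t=U+\sum_{l<i}w_l+tw_i$. Then $R(w)=\sum_ir_i$, with
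\[
r_i=\int_0^1dX(v_i^t)w_i\,dt-T_{\ell(w)}w_i .
\]
For $s_0$ large we have $\|r_i\|_0\lesssim2^{-i(\rho+3)}\|w_i\|_0$. Indeed, (F3) replaces $dX(v_i^t)$ by $\Op(\ell(v_i^t-U))$ with this error. Next, $\|v_i^t-U-w\|_{s_1}\lesssim2^{-i(s_0-s_1)}$ for $s_1\le s_0$. Finally, $\Op(\ell(w))-T_{\ell(w)}$, applied to $w_i$, involves only frequencies $\gtrsim2^i$ of the symbol.

By (F2), $\|r_i\|_{\sigma'}\lesssim2^{i(\sigma'+s_*)}\|w_i\|_0$ for every $\sigma'$. Interpolating with $\sigma'$ large gives $\|r_i\|_{\sigma+\rho+1}\lesssim2^{-i}\|w\|_\sigma$. So $R$ is bounded into $H^{\sigma+\rho+1}$.

Given $r$, the map $R$ also has $r$ bounded derivatives into $H^{\sigma-1}$, if $s_0$ is large. Apply the Landau--Kolmogorov inequality in $w$ to each dyadic block of $R(w)$. If $r>(k+1)(\rho+2)$, the derivatives of order $\le k+1$ are bounded into $H^{\sigma+\rho}$ on a smaller ball.
\end{proof}

We shall also use a standard sublevel estimate.

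\begin{lemma}\label{sub}
Let $f$ be defined on a ball of radius $r\le1$, with $|\pa^\beta f|\le M$ for $1\le|\beta|\le k+1$. Assume that $\max_{|\beta|\le k}|\pa^\beta f|\ge b$ at the center, and that $r\le c_kb/M$ with $c_k$ small. Then $\operatorname{meas}\{|f|<\varepsilon\}\le C_k(\varepsilon/b)^{1/k}$.
\end{lemma}

Indeed, some directional derivative of order $\le k$ of $\operatorname{Re}f$ or $\operatorname{Im}f$ has modulus $\gtrsim b$ on the whole ball, and the one-dimensional van der Corput estimate applies on each line.

\subsection{The linearized operator}
For a perturbation $w=(\zeta,\phi)$ put
\[
\cG w=(Z_+,Z_-),\qquad Z_\pm=\zeta\pm\ii\jap D^{1/2}(\phi-B\zeta),\qquad H=\ii\,\cG L\cG^{-1}.
\]
By (F2), in the variables $(\zeta,\phi-B\zeta)$ the operator $L$ is
\begin{equation}\label{good}
\begin{pmatrix}-\operatorname{div}(\mathbf W\,\cdot)&G(\eta)\\-\fa&-\mathbf W\cdot\nabla\end{pmatrix},\qquad \mathbf W=W\be .
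\end{equation}
Thus $H$ is $WD_1$ plus an operator of order $1/2$, and $H:H^1\to L^2$ is analytic in $\theta$.

We call \emph{sector} $n_2$ the closed span of the functions $e^{\ii An\cdot x}$, $n_1\in\Z$. Each sector is invariant. Since $W\ne0$, on each sector
\begin{equation}\label{ell}
\|Z\|_1\lesssim\|HZ\|_0+\jap{n_2}\|Z\|_0,
\end{equation}
and $H$ has compact resolvent there. The operator $H$ commutes with the conjugation of Fourier coefficients, so its spectrum in each sector is symmetric about the real axis. Spectral stability therefore means that all eigenvalues of $H$ are real. The map $S$ sends an eigenvalue $\mu$ in sector $n_2$ to $-\mu$ in sector $-n_2$.

\begin{lemma}[The zero eigenvalue]\label{zero}
Let $U\ne0$, and let $K$ be the generalized kernel of $L$ in sector $0$. Then $\dim K$ is even and at least $4$. If $\dim K=4$, then $K=K_0\oplus K_1$, where
\[
K_0=\operatorname{span}\{\pa_1U,(0,1)\},\qquad LK\subset K_0,\qquad S=-1\text{ on }K_0,\qquad S=1\text{ on }K_1 .
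\]
\end{lemma}

\begin{proof}
$L$ is antisymmetric for the symplectic form $\int(\zeta\phi'-\phi\zeta')$. Hence $K$ is orthogonal to its spectral complement, and is a symplectic subspace. It contains $K_0$, which is isotropic and lies in $\ker L$. So $\dim K\ge4$.

In case of equality $K_0$ is Lagrangian in $K$. It is orthogonal to $LK$, and so contains $LK$. Finally $S$ is anti-symplectic, so its two eigenspaces in $K$ are isotropic, hence two-dimensional.
\end{proof}

\section{Reduction to constant coefficients up to smoothing remainders}\label{sec:red}

Define $m\ne0$ by $m^{-1}=\frac1{2\pi}\int_0^{2\pi}W^{-1}dx_1$.

\begin{prop}\label{red}
There is an operator $\cT$, which preserves the sectors and is an isomorphism of every $H^\sigma$, such that
\[
\cT H\cT^{-1}=\cD+\cR,\qquad \cD=\operatorname{diag}\big(d(D),-d(-D)\big),
\]
where $\cR$ is infinitely smoothing and $d$ is a real symbol with
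\begin{equation}\label{dexp}
d(\xi)\sim m\xi_1+\sum_{k\ge1}F_k(\xi),\qquad F_k(-\xi)=(-1)^{k-1}F_k(\xi).
\end{equation}
The function $F_k$ is homogeneous of degree $1-k/2$, analytic in $(\xi,\varsigma)$, and independent of the lattice. The expansion can be differentiated in $\varsigma$, and all bounds are locally uniform in $\theta$.
\end{prop}

\begin{proof}
For later use we describe the steps for an equation $\ii\pa_tZ=HZ$ coming from \eqref{good} with time-dependent $\eta,\mathbf W,\fa$. A change of variables $\cT$ then replaces $H$ by $\cT H\cT^{-1}+\ii(\pa_t\cT)\cT^{-1}$. In the present proof $\pa_t=0$.

Let $E=\operatorname{diag}(1,-1)$ and let $\fs$ exchange the two components. The homogeneous components $H_l$, $l\in\frac12\Z$, of the symbol of $H$ satisfy
\begin{equation}\label{sym}
H_l(x,\xi)=\overline{H_l(-x,\xi)},\qquad H_l(x,\xi)=-\fs\overline{H_l(x,-\xi)}\fs,\qquad H_l=(-1)^{2l}\fs H_l\fs .
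\end{equation}
The first two identities express reversibility and reality. The third holds because the symbol of $L$ has only integer degrees, and changing the sign of $\jap D^{1/2}$ exchanges $Z_+$ and $Z_-$. These three involutions respect the composition of symbols. Each generator below is the unique normalized solution of an equation having the same symmetries, so \eqref{sym} is preserved.

\emph{Step 1: symmetrization.} Take $\cT=\exp\Op(b\fs)$, with $b=\frac14\log(\fa|\xi|/\lambda)$. The symbol becomes $\mathbf W\cdot\xi+\sqrt{\fa\lambda}\,E$ plus terms of order $\le0$.

\emph{Step 2: straightening the transport.} The substitution $Z=Z'\circ\kappa$, with $\kappa$ a diffeomorphism, replaces $\mathbf W$ by $(\pa_t\kappa+\mathbf W\cdot\nabla\kappa)\circ\kappa^{-1}$. The component of degree $1/2$ remains a positive multiple of $E$. The choice $\kappa(x)=(m\int_0^{x_1}W^{-1},x_2)$ turns $\mathbf W$ into the constant vector $\mathbf m=m\be$.

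\emph{Step 3: diagonal terms.} Let $l\le1/2$, and suppose that the components of degree $>l$ are diagonal and independent of $x$. Let $f$ be the diagonal part of $H_l$. Solve
\begin{equation}\label{hom}
(\pa_t+\mathbf m\cdot\nabla)g=f-f_{\rm av},\qquad f_{\rm av}\text{ independent of }x .
\end{equation}
Here $f_{\rm av}$ is the mean of $f$, and $g$ is obtained by integrating in $x_1$, with zero mean. Take $\cT=\exp(\ii\Op g)$. For $l=1/2$ the symbol $g$ is real, and we replace $\Op g$ by its self-adjoint part. Then $\cT$ is an isomorphism of every $H^\sigma$, and the Lie series gives the asymptotic expansion of the conjugated operator \cite{BGMR,FMT}. The effect in degree $l$ is to replace $f$ by $f_{\rm av}$. The commutator with the dispersive term has degree $l-1/2$ and does not interfere.

\emph{Step 4: off-diagonal terms.} After Step 3 with $l=1/2$, the component of degree $1/2$ is $F_1E$, with $F_1>0$. For $l\le0$, let $g$ be the off-diagonal symbol of degree $l-1/2$ such that $[F_1E,g]$ is the off-diagonal part of $H_l$. Then $\cT=\exp\Op g$ removes this part.

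We perform Steps 3 and 4 for $l=0,-1/2,\dots$. By Borel's lemma, the product of the factors of negative order can be realized as the identity plus an operator of negative order with $L^2$ norm less than $1/2$. The limiting symbol is diagonal and independent of $x$. By \eqref{sym} it is real, and its second entry has the two expansions $-d(-\xi)$ and $m\xi_1+\sum(-1)^kF_k(\xi)$. This gives the parity of $F_k$. Each $F_k$ is obtained by finitely many operations which preserve analyticity and do not involve the lattice.
\end{proof}

\section{Spectral analysis of the linearized operator}\label{sec:spec}

We say that $j=An$ is \emph{$\tau$-separated} at $\theta$ if $d(j)$ is at distance at least $|j|^{-\tau}$ from all other diagonal entries of $\cD$ in the sector of $j$. When $\theta$ varies, $n$ is kept fixed.

\begin{lemma}\label{gap}
For almost every $\theta$ there is $\tau$ such that all but finitely many $j$ are $\tau$-separated. For the local family and a compact set $\mathcal K$, the set of $(h,p,q)\in\mathcal K$ at which some $An$ with $|n|\ge J$ is not $4$-separated has measure $O(1/J)$, uniformly for small $a$, including $a=0$.
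\end{lemma}

\begin{proof}
Let $j'=j+k\be$. Both $d(j)-d(j')$ and $d(j)+d(-j')$ equal $-km+O(|j|^{1/2}+|k|^{1/2})$. They are therefore at least $|km|/2$ in modulus if $|k|\ge C|j|^{1/2}$. For the other $k$,
\[
d(j)-d(j')=-k\big(m+O(|j|^{-1/2})\big),\qquad \frac{d(j)+d(-j')}m=\frac{2F_1(j)}m-k+O(1),
\]
and the second formula can be differentiated in $\varsigma$. Only the second quantity can be small.

For each unit vector $\xi$ the analytic function $\varsigma\mapsto F_1(\xi)/m$ is not constant, since it equals $-1/\sqrt{\tanh h}$ at $a=0$. By compactness, locally in $\varsigma$ and uniformly in $\xi$, one of its derivatives of order between $1$ and some $k_0$ is bounded below. By Lemma \ref{sub}, each pair $(j,k)$ excludes a set of measure $O(|j|^{-\tau/k_0})$. This is summable for $\tau=4k_0$, and the Borel--Cantelli lemma applies. For fixed small $a$ we can use the first derivative in $h$, so that $k_0=1$.
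\end{proof}

\begin{lemma}[Large eigenvalues]\label{large}
Let $\theta_0$ lie in a compact set, and let $j$ be $\tau$-separated at $\theta_0$, with $|j|$ large. Then the disc of radius $|j|^{-\tau}/4$ around $d(j)$ contains exactly one eigenvalue $\mu_j$ of $H$ in the sector of $j$. It is simple and real, and
\begin{equation}\label{asym}
\pa_\theta^\beta\big(\mu_j-d(j)\big)(\theta_0)=O(|j|^{-\infty})\qquad\text{for every }\beta .
\end{equation}
The corresponding eigenvector of $\cD+\cR$ is $v_j+O(|j|^{-\infty})$ in every $H^\sigma$, where $v_j=(e^{\ii j\cdot x},0)$.
\end{lemma}

\begin{proof}
Let $z$ lie on the boundary circle. The entries of $\cD$ with $|j'|\le|j|/2$ are at distance $\gtrsim|j|$ from $z$, and the others are at distance $\gtrsim|j|^{-\tau}$. Since $\cR$ is smoothing, $\cR(\cD-z)^{-1}$ has norm $O(1/|j|)$ on every $H^\sigma$. Thus the resolvent of $\cD+\cR$ is $O(|j|^\tau)$ on the circle, and the Riesz projection $\Pi$ has rank one. The eigenvalue is real by symmetry.

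We have $\cR v_j=O(|j|^{-\infty})$. The resolvent identity then gives $\Pi v_j=v_j+O(|j|^{-\infty})$. The identity $(\mu_j-d(j))\Pi v_j=\Pi\cR v_j$ gives \eqref{asym} for $\beta=0$.

The same argument, with the same circle, works for real $\theta$ with $|\theta-\theta_0|\ll|j|^{-\tau-1}$. By \eqref{ell} and a Neumann series, $\mu_j$ is holomorphic and $O(|j|)$ on a complex ball of comparable radius. Cauchy estimates and interpolation give \eqref{asym} for all $\beta$.
\end{proof}

By symmetry, the entries $-d(j)$ give the eigenvalues $-\mu_j$. Suppose that all $An$ with $|n|\ge J$ are $\tau$-separated, with $J$ large. The operator which replaces the corresponding basis vectors by the eigenvectors, and fixes the other basis vectors, is the identity plus a smoothing operator of small $L^2$ norm. It puts $\cD+\cR$ in block triangular form. Hence:

\smallskip
(T) \emph{The spectrum of $H$ consists of the $\pm\mu_j$, $|n|\ge J$, and of the eigenvalues of a finite matrix. This matrix involves only the sectors $|n_2|<J$, and its norm is at most $C(J)$, locally uniformly in $\theta$.}

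\begin{proof}[Proof of Theorem \ref{most}]
By Lemma \ref{gap}, (T) holds outside a subset of $\mathcal K$ of measure $O(1/J)$. It remains to consider the eigenvalues of modulus $\le C(J)$ in the sectors $|n_2|<J$.

At $a=0$ the eigenvalues are $-cj_1\pm\Omega(j)$. Four of them, with $j=0,\pm\be$, vanish identically. In each sector the others are distinct non-zero analytic functions of $(h,p,q)$. So for almost every $(h,p,q)$ they are simple. By continuity and symmetry, any finite number of them stay real for small $a$. The four zeros persist by Lemma \ref{zero}. Thus the upper limit, as $a\to0$, of the measure of the unstable set is $O(1/J)$. Now let $J\to\infty$.
\end{proof}

We call $\theta$ \emph{regular} if it satisfies the first conclusion of Lemma \ref{gap}, if $U\neq0$ and $\dim K=4$, and if all other eigenvalues are algebraically simple in their sector. A \emph{mode} is a pair $\alpha=(n_2,\mu)\neq(0,0)$, where $\mu$ is an eigenvalue of $H$ in sector $n_2$. We set
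\begin{equation}\label{nu}
\mu_\alpha=\mu,\qquad \nu_\alpha=\mu-mpn_2,\qquad \jap\alpha=1+|n_2|+|\mu| .
\end{equation}
Then $-\alpha$ is also a mode, and $\nu_{-\alpha}=-\nu_\alpha$.

\begin{lemma}[Diagonalization]\label{diag}
Let $\theta_0$ be regular. There are $O(J^2)$ modes with $\jap\alpha\le J$. Every smooth $w$ is the sum of an element of $K$ and of $\sum_\alpha z_\alpha(w)e_\alpha$, where $Le_\alpha=-\ii\mu_\alpha e_\alpha$, $Se_\alpha=e_{-\alpha}$, and for every $s$
\begin{equation}\label{basis}
\|e_\alpha\|_s\lesssim\jap\alpha^{s+1},\qquad |z_\alpha(w)|\lesssim\jap\alpha^{1-s}\|w\|_s .
\end{equation}
Moreover there is $C$ such that, for $J\ge2$, the modes with $\jap\alpha\le2J$ extend holomorphically to $|\theta-\theta_0|<J^{-C}$ and move by less than $1$ there. At each real point of this ball they include all modes with $\jap\alpha\le J$.
\end{lemma}

\begin{proof}
In each sector the two blocks in (T) have disjoint spectra. So a further conjugation, by the identity plus a smoothing operator of finite rank, makes the operator diagonal apart from a nilpotent block of size $4$. The total conjugation is an isomorphism of every $H^\sigma$. The maps $\cG^{\pm1}$ lose at most half a derivative, and $\jap\alpha\simeq|j|$ for $\mu_\alpha=\pm\mu_j$. This gives the count and \eqref{basis}. By simplicity we may normalize $e_{-\alpha}=Se_\alpha$.

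In a sector, distinct eigenvalues with $\jap\alpha\le3J$ are $\gtrsim J^{-\tau}$ apart. The resolvent is bounded by a fixed power of the inverse distance to the spectrum. The last statement follows from \eqref{ell}, a Neumann series and Lemma \ref{zero}.
\end{proof}

\section{Non-degeneracy of the frequencies}\label{sec:nondeg}

\subsection{The frequency shift}
We work with the local family. By \eqref{good}, $\mu$ is an eigenvalue of $H$ if and only if
\[
P(\mu)=G(\eta)-(\mu-D_1W)\,\fa^{-1}(\mu-WD_1)
\]
has a kernel. From \eqref{stokes}, up to $O(a^3)$ and to terms of order $a^2$ with zero mean,
\[
V_1=\frac ac\cos x_1+\frac{a^2c}2,\qquad \fa^{-1}=1+ac^2\cos x_1+\frac{a^2}2(c^4-1).
\]
In particular
\begin{equation}\label{mexp}
m=-c_*+a^2\Big(\frac c2+\frac1{2c^3}\Big)+O(a^3).
\end{equation}
Let $\xi\in\Gamma^*\setminus\{0\}$, $\epsilon=\pm$ and $\omega=\epsilon\Omega(\xi)$. If the eigenvalue $-c\xi_1+\omega$ is simple at $a=0$, it continues as
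\[
\mu_\epsilon(\xi)=-c_*\xi_1+\omega+a^2Q_\epsilon(\xi)+O(a^3).
\]
By \eqref{Gexp}, to first order $P$ couples $\xi$ with $\xi\pm\be$ through the entries $aK_\pm/2$, and its unperturbed diagonal entries at $\xi\pm\be$ are $-\Delta_\pm$, where
\begin{align*}
K_\pm&=\xi\cdot(\xi\pm\be)-G_\xi G_{\xi\pm\be}-c^2\omega(\omega\pm c)+c^{-1}\big(\xi_1(\omega\pm c)+(\xi_1\pm1)\omega\big),\\
\Delta_\pm&=(\omega\pm c)^2-G_{\xi\pm\be}.
\end{align*}
Second order perturbation theory therefore gives
\begin{equation}\label{Q}
2\omega Q_\epsilon=-\frac{|\xi|^2G_\xi}2+\frac{G_\xi^2}4(G_{\xi+\be}+G_{\xi-\be})+\frac{1-c^4}2\omega^2+2c\omega\xi_1-\frac{\xi_1^2}{2c^2}+\sum_\pm\frac{K_\pm^2}{4\Delta_\pm}.
\end{equation}
The function $\Omega$ is strictly subadditive. Hence, for $0<h\le\infty$, the denominators $\Delta_\pm$ do not vanish, except for the zero eigenvalues at $\xi=\pm\be$. At $h=\infty$, formula \eqref{Q} gives the familiar values $Q_+(n\be)=n$ for $n\ge2$, and $Q_-(\be)=1$.

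\subsection{Finitely many frequencies}

\begin{lemma}\label{finite}
Let $(\epsilon,n)$ range over a finite set of pairs such that either $n_2>0$, or $n_2=0$, $n_1\ge1$ and $(\epsilon,n_1)\neq(+,1)$. If
\[
\sum b_{\epsilon,n}\big(\mu_\epsilon(An)-mpn_2\big)+b_0m=O(a^3)
\]
for $(h,p,q)$ in an open set, then all the constants $b_{\epsilon,n}$ and $b_0$ vanish.
\end{lemma}

\begin{proof}
By analyticity, the coefficients of $1$ and $a^2$ vanish for all $(h,p,q)$.

\emph{Step 1: oblique vectors.} For almost every $(p,q)$, the lengths of pairwise non-parallel lattice vectors are rationally independent. Indeed, the functions $1$ and $((p+x)^2+q^2)^{1/2}$, $x\in\mathbb Q$, are linearly independent, as one sees at $q=0$. Fix such a lattice. For large $h$, the coefficient of $a^2$ is a convergent power series in the variables $e^{-2h|j|}$, where $j$ ranges over $\be$ and the vectors $An$, $An\pm\be$.

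Suppose that some $b_{\epsilon,n}$ with $n_2>0$ is not zero. Among these $n$, take those with $(n_1+1)/n_2$ maximal, and among them the one with $n_2$ minimal. Put $\xi=An$. Every other vector of our list which is parallel to $\xi+\be$ is strictly longer. So the exponential $e^{-2h|\xi+\be|}$ arises only from the term linear in $G_{\xi+\be}-|\xi+\be|$ in $Q_\pm(\xi)$. At $h=\infty$, \eqref{Q} gives
\[
2\omega\frac{\pa Q_\epsilon}{\pa G_{\xi+\be}}=\frac14\Big(G_\xi-\frac{K_+}{\Delta_+}\Big)^2=\frac{(1+\omega)^2(|\xi|-\xi_1)^2}{\Delta_+^2},\qquad\omega=\epsilon|\xi|^{1/2}.
\]
Hence $\sum_\epsilon\epsilon\, b_{\epsilon,n}(1+\omega)^2\Delta_+^{-2}=0$ for almost every $\xi$ with $\xi_2>0$, and so for all of them. Taking $|\xi|=1$ gives $b_{+,n}=0$, and then $b_{-,n}=0$. This is a contradiction.

\emph{Step 2: multiples of $\be$.} We now write $n$ for $n_1$. Let $n$ be the largest index which occurs, and suppose $n\ge2$. The identities extend meromorphically to $\operatorname{Re}h>0$. As $h\to\ii\pi/(2n)$, $\Omega(n\be)$ is unbounded while the lower frequencies stay bounded. So the identity at order $1$ gives $b_{+,n}=b_{-,n}\neq0$. We shall find a depth at which exactly one term of order $a^2$ has a pole.

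Put $\varkappa=e^{2h}$, so that $|\varkappa|>1$, and
\[
(k_1,k_2,k_3)=(1,n,-n-1),\qquad (w_1,w_2,w_3)=(\varkappa^{n+1},1,\varkappa),\qquad g_i=k_i\tanh(k_ih).
\]
Then $\tanh(k_1h)=(w_3-w_2)/(w_3+w_2)$, and cyclically. Let $\Lambda_n$ be the product over $\epsilon=\pm$ of the denominators $\Delta_+$ at $n\be$. The product of the denominators $\Delta_-$ is $\Lambda_{n-1}$. We have
\begin{equation}\label{factor}
\Lambda_n=\sum_ig_i^2-2\sum_{i<l}g_ig_l=-\frac{4(w_1w_2w_3)^2}{\prod_{i<l}(w_i+w_l)^2}\Big(\sum_ik_iw_i^2\Big)\Big(\sum_ik_iw_i^{-2}\Big).
\end{equation}
To check this, fix generic $w_i$ and view both sides as quadratic forms on the plane $\sum k_i=0$. If $\sum k_iw_i^2=0$, then $k_1=t^2(w_3^2-w_2^2)$ and cyclically, for some $t$. Then $g_i=\omega_i^2$, where
\begin{equation}\label{triad}
\omega_1=t(w_3-w_2),\qquad \omega_2=t(w_1-w_3),\qquad \omega_3=t(w_2-w_1).
\end{equation}
Since $\sum\omega_i=0$, the left side vanishes. Replacing $w_i$ by $w_i^{-1}$ gives the other factor, and $k=(0,1,-1)$ gives the constant.

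The last two factors in \eqref{factor} are $P_n(\varkappa^2)$ and $P_n(\varkappa^{-2})$, where
\[
P_n(y)=y^{n+1}-1-(n+1)(y-1).
\]
The root $y=1$ is exactly double, so $P_n$ has another root $y$. Any root other than $1$ satisfies $1+y+\dots+y^n=n+1$, hence $|y|>1$. It is not a root of any $P_{n'}$ with $1\le n'<n$. Otherwise the function
\[
r\longmapsto|y|^{2r}-|1+r(y-1)|^2
\]
would vanish at $0,1,n'+1,n+1$, although its third derivative is positive.

Therefore, at both values $\varkappa=\pm\sqrt y$, we have $\Lambda_n=0$ and $\Lambda_{n'}\neq0$ for $1\le n'<n$. For the index $(-,1)$ we have $\Delta_-=4c^2\ne0$. So the only vanishing denominator is $\Delta_+$ at $n\be$. It vanishes for exactly one $\epsilon$, because $c\,\omega\ne0$.

For this $\epsilon$ the triple $(c,\omega,-\omega-c)$ has the form \eqref{triad}, and
\[
\frac{K_+}{\omega(\omega+c)}=\sum_{i<l}\Big(\frac{k_ik_l}{\omega_i\omega_l}+\omega_i\omega_l\Big)=4t^2\sum_{i<l}w_iw_l=4t^2\varkappa\,(1+\varkappa^n+\varkappa^{n+1}).
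\]
The last factor cannot vanish at both $\varkappa$ and $-\varkappa$. At one of them, $Q_\epsilon(n\be)$ has a pole and all the other terms are regular. This is a contradiction.

\emph{Step 3.} We are left with $b\mu_-(\be)+b_0m=O(a^3)$. At $a=0$ this gives $b_0=-2b$. By \eqref{stokes}, \eqref{mexp} and \eqref{Q}, the coefficient of $a^2$ in $\mu_-(\be)-2m$ tends to $-1/2$ as $h\to\infty$. So $b=b_0=0$.
\end{proof}

\subsection{Frequencies at infinity}
A \emph{point functional of type $k$} acts on functions on $\R^2\setminus\{0\}$ which are homogeneous of degree $1-k/2$ and have parity $(-1)^{k-1}$. It is a finite sum
\[
T_kf=\sum_{i,l}t_{i,l}\,\pa_1^lf(x_i,1)+\sum_lt_l\,\pa_2^lf(1,0),
\]
where the $x_i$ are distinct real numbers.

\begin{lemma}\label{infty}
The finite sequences $(T_k)$ of point functionals such that $\sum_kT_k(F_k\circ A)=0$ on an open subset of $\Theta$ form a space of dimension at most $4$.
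\end{lemma}

\begin{proof}
By analyticity the identity holds on $\Theta$. Let $F_k^{(2)}$ be the coefficient of $a^2$ in $F_k$. Apply \eqref{asym} at $a=0$, as Lemma \ref{gap} allows for almost every $(h,p,q)$. Since lattice directions are dense, $F_k^{(2)}$ is the component of degree $1-k/2$ of $Q_+$.

In \eqref{Q} we may replace $G_\xi$ by $|\xi|$, and we expand $1/\Delta_\pm$ around $\pm1/(2c\omega)$. Each homogeneous component is then a Laurent polynomial in $c$. To find its lowest term, give weight $1$ to $c$ and weight $-2l$ to a function of degree $l$ in $\xi$. With $\omega=|\xi|^{1/2}$ and $v=\pa_1\omega$,
\begin{align*}
\Delta_\pm&=\pm2\omega(c-v)+(c^2-v^2-\omega\pa_1v)+(\text{weight}\ge4),\\
K_\pm&=2\xi_1\omega/c\pm(\xi_1+\omega/c)+(\text{weight}\ge0).
\end{align*}
The sum of the first four terms of \eqref{Q} has weight $\ge-2$. In the last sum, the terms of weight $-8$ cancel. The part of lowest weight, $-6$, is
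\[
-\frac{\xi_1^2}{2c^2}+\frac{\xi_1(\xi_1+\omega/c)}{c(c-v)}-\frac{\xi_1^2(c^2-v^2-\omega\pa_1v)}{2c^2(c-v)^2}=\frac\omega{2c^2}\,\pa_1\Big(\frac{\xi_1^2}{c-v}\Big).
\]
Hence $F_k^{(2)}=\frac14c^{-3-k}\Phi_k$ plus higher powers of $c$, where
\[
\Phi_k=\pa_1(\xi_1^2v^k)=2^{-k}\,\xi_1^{k+1}\,|\xi|^{-\frac{3k}2-2}\Big(\big(2-\tfrac k2\big)\xi_1^2+(k+2)\xi_2^2\Big).
\]
If $k$ is the largest index with $T_k\neq0$, the coefficient of $a^2c^{-3-k}$ gives
\[
\sum_{i,l}t_{i,l}\,\pa_1^l\Phi_k(x_i+p,q)+\sum_lt_l\,\pa_y^l\big[\Phi_k(1+py,qy)\big]_{y=0}=0 .
\]
The second sum is a polynomial in $(p,q)$. Let $p\to-x_i+\ii q$ within the strip $|\operatorname{Im}p|<q$. The term $(i,l)$ blows up with exact order $3k/4+1+l$, and the terms with other $i$ stay bounded. So all $t_{i,l}$ vanish.

The $l$-th term of the second sum is homogeneous of degree $l$ in $(p,q)$, so each term vanishes separately. Now
\[
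2^k\Phi_k(1+py,qy)=\big(2-\tfrac k2\big)(1+py)^{1-\frac k2}+\tfrac{3k^2}8\,q^2y^2(1+py)^{-1-\frac k2}+O(q^4).
\]
Thus $t_l=0$, except possibly when $k\in\{2,4\}$ and $l\le1$. The bound on the dimension follows.
\end{proof}

\section{Transversality and measure estimates}\label{sec:meas}

\subsection{Analytic continuation}
Fix sectors $n^1,\dots,n^r\ge0$, with $r\ge1$. A \emph{selection} at $\theta$ is a choice of eigenvalues $\mu_i$ in sector $n^i$ which are different entries of the spectrum listed with multiplicity. In sector $0$ we first delete four zeros and group the remaining eigenvalues in pairs $\pm\mu$. Each pair may be used at most once.

\begin{prop}\label{indep}
Let $b_0,\dots,b_r$ be constants, with $b_1,\dots,b_r\neq0$. The set of $\theta$ at which some selection satisfies $\sum_ib_i(\mu_i-mpn^i)+b_0m=0$ has measure zero.
\end{prop}

\begin{proof}
Suppose that the circle $|z|=R$ avoids the spectrum of these sectors at $\theta$. Let $P_R$ be the product of the left-hand sides over all selections with $|\mu_i|<R$. By Lemma \ref{zero}, the characteristic polynomial of the eigenvalues of sector $0$ in the disc is even and divisible by $z^4$. So $P_R$ is a polynomial in the coefficients of the characteristic polynomials, and is holomorphic near $\theta$. It suffices to show that no $P_R$ vanishes identically.

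Suppose that one does. Join $\theta$ by a path to a point $(0,h,p,q)$ of the local family at which all eigenvalues, apart from the four zeros, are simple. Along the path, the number of entries of $\cD$ in our sectors with modulus in an interval of length $3$ is bounded. So at each point, and for each large $R$, there is $R'\in[R,R+1]$ such that the circle $|z|=R'$ is at distance $\gtrsim1$ from these entries. On this circle $\cR(\cD-z)^{-1}$ is small, so the resolvent of $H$ is bounded. By \eqref{ell}, the circle avoids the spectrum on a complex ball of radius $1/(CR)$.

On that ball $P_{R'}$ is holomorphic. Near the center it is a multiple of $P_R$, so it vanishes identically. We can thus advance along the path by $1/(2CR)$, at the price of increasing $R$ by at most $1$. Since the harmonic series diverges, we reach the end in finitely many steps. There $P_R$ is a product of analytic functions of the form considered in Lemma \ref{finite}. None of them vanishes identically, a contradiction.
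\end{proof}

Apply this to $\mu_1-\mu_2$ in a single sector, and to $\mu_1$ in sector $0$. Together with Lemma \ref{gap}, it shows that \emph{almost every $\theta$ is regular}. It also shows that at a regular point the germs $m$ and $\nu_\alpha$, with one $\alpha$ from each pair $\pm\alpha$, are linearly independent.

\subsection{Transversality}
A \emph{divisor of order $N$} is a function
\[
f=\nu_{\alpha_1}+\dots+\nu_{\alpha_r}+km,\qquad r\le N,\quad k\in\Z .
\]
It is \emph{trivial} if $k=0$ and the $\alpha_i$ can be split into pairs $\{\alpha,-\alpha\}$. Put $\jap f=\max(1,\jap{\alpha_1},\dots,\jap{\alpha_r})$.

\begin{prop}[Transversality]\label{trans}
Let $\theta_0$ be regular. For every $N$ there is $C$ such that every non-trivial divisor of order $N$ satisfies
\[
\max_{|\beta|\le C}|\pa^\beta f(\theta_0)|\ge C^{-1}\jap f^{-C}.
\]
\end{prop}

\begin{proof}
\emph{Step 1: compactification.} Let $\mathcal C=\R\times\mathbb S^1\subset\R^3$, with points $x=(z,\vartheta)$. For $n\in\Z^2\setminus\{0\}$ put
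\[
x_n=\big(|n|^{-1/2},\,n/|n|\big),\qquad E_n=\tfrac12|n|^{1/2}(\delta_{x_n}+\delta_{-x_n}).
\]
By the parity in \eqref{dexp} and Borel's lemma, there is a smooth function $\widetilde F(x;\theta)$, even in $x$, with Taylor series $\sum_kz^{k-1}F_k(A\vartheta)$ at $z=0$. By (T) and \eqref{asym}, each large mode corresponds, up to sign, to a unique $n$, and
\begin{equation}\label{En}
\nu_\alpha=mn_1+E_n\widetilde F+O(|n|^{-\infty})
\end{equation}
together with all derivatives at $\theta_0$.

Call \emph{boundary functional} a real even distribution $T$ on $\mathcal C$ with finite support in $\{z=0\}$. Boundary functionals correspond bijectively to finite sequences of point functionals, and $T\widetilde F=\sum_kT_k(F_k\circ A)$. In particular $T\widetilde F$ is analytic in $\theta$.

Say that a distribution $T$ on $\mathcal C$ has \emph{length $\le\ell$} if it annihilates a product $I_1\cdots I_\ell$, where $I_i$ is the ideal of smooth functions vanishing at a point of $\mathcal C\cap\{|z|\le1\}$. Length is subadditive. For such $T$,
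\begin{equation}\label{kergin}
|T\varphi|\le C_\ell\,|T|\,\|\varphi\|_{C^\ell},\qquad |T|:=\max_{|\beta|<\ell}|T(x^\beta)|,
\end{equation}
uniformly in the points. This is an interpolation estimate in the spirit of \cite{Ke}. To prove it, extend $\varphi$ to $\R^3$ and write $\varphi(x)=\varphi(y)+(x-y)\cdot\int_0^1\nabla\varphi(y+t(x-y))\,dt$ at the first point $y$. Repeat this on the integrals at the second point, and so on. Modulo $I_1\cdots I_\ell$, the function $\varphi$ is then a polynomial of degree $<\ell$ with coefficients $O(\|\varphi\|_{C^\ell})$.

\emph{Step 2: a sequence of bad divisors.} If the statement fails, there are non-trivial divisors $f_i$ with
\begin{equation}\label{bad}
|\pa^\beta f_i(\theta_0)|\le i^{-1}\jap{f_i}^{-i},\qquad|\beta|\le i .
\end{equation}
Cancel opposite modes and pass to a subsequence. Then $f_i$ consists of a fixed integer combination of fixed modes $\alpha_1,\dots,\alpha_r$, distinct up to sign, a multiple of $m$, and a fixed number of modes which tend to infinity.

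For $\mathbf t=(b_1,\dots,b_r,b_0,T)$ put
\[
f[\mathbf t]=\sum_lb_l\nu_{\alpha_l}+b_0m+T\widetilde F .
\]
By \eqref{En}, $f_i=f[\mathbf t_i]+O(J_i^{-\infty})$ with all derivatives at $\theta_0$. Here the last component of $\mathbf t_i$ is a combination of at most $N$ distinct $E_n$ with non-zero integer coefficients, and $J_i\to\infty$ is the least $|n|$ which occurs. If no mode tends to infinity, this component and the error are zero.

Let $\mathcal N$ be the space of real $\mathbf t$ such that $T$ is a boundary functional and $f[\mathbf t]$ vanishes near $\theta_0$. It is finite-dimensional by Lemma \ref{infty}. So the distributions occurring in $\mathbf t_i+\mathcal N$ have length at most some $\ell$ independent of $i$. Let $d_i$ be the distance from $\mathbf t_i$ to $\mathcal N$ for $\sum_l|b_l|+|T|$.

\emph{Step 3: a lower bound for $d_i$.} If no mode tends to infinity, $\mathbf t_i$ is a non-zero integer vector with $T=0$. The subspace $\{T=0\}$ meets $\mathcal N$ only at $0$, by Proposition \ref{indep}. Hence $d_i\gtrsim1$.

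Otherwise take $n$ occurring in $\mathbf t_i$ with $|n|=J_i$. The point $x_n$ is at distance $\gtrsim J_i^{-3/2}$ from $\{z=0\}$ and from all other points $\pm x_{n'}$. Apply \eqref{kergin} to a bump function of that width centered at $x_n$. This gives $d_i\gtrsim J_i^{-3\ell/2}$.

\emph{Step 4: the limit.} Let $\mathbf n_i\in\mathcal N$ realize the distance, and put $\mathbf t_i'=(\mathbf t_i-\mathbf n_i)/d_i$. By \eqref{kergin} a subsequence converges, in the sense of distributions, to some $\mathbf t$. Its last component is a boundary functional. Its distance from $\mathcal N$ is $1$, because this distance depends only on finitely many moments.

On the other hand $f[\mathbf t_i']=f[\mathbf t_i]/d_i$. By \eqref{bad} and Step 3, every derivative of this function at $\theta_0$ tends to $0$. So all derivatives of the analytic function $f[\mathbf t]$ vanish at $\theta_0$. Thus $\mathbf t\in\mathcal N$, a contradiction.
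\end{proof}

\subsection{Measure estimates}

\begin{thm}[Non-resonance of all orders]\label{dioph}
Almost every $\theta\in\Theta$ is regular and has the following property. For every $N$ there are $\gamma,\tau>0$ such that $|f(\theta)|\ge\gamma\jap f^{-\tau}$ for all non-trivial divisors $f$ of order $N$.
\end{thm}

\begin{proof}
Fix $N$ and a relatively compact coordinate ball. Let $\Theta_C$ be the set of its regular points at which Proposition \ref{trans} holds with the constant $C$, and at which Lemma \ref{diag} gives at most $CJ^2$ modes and the radius $J^{-C}$. It suffices to treat each $\Theta_C$.

For large dyadic $J$, cover $\Theta_C$ by polynomially many balls of radius $J^{-C'}$ centered in $\Theta_C$. In each ball, every non-trivial divisor with $\jap f\le J$ is the continuation of a non-trivial divisor at the center with $\jap f\le2J$. Only $|k|\lesssim J$ matters, so there are polynomially many functions to consider.

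Their derivatives of order $\le C+1$ are polynomially bounded, by Cauchy estimates. If $C'$ is large, Proposition \ref{trans} allows us to apply Lemma \ref{sub}. So the set where one of them is smaller than $J^{-\tau}$ has measure $\lesssim J^{C''-\tau/C}$, with $C''$ independent of $\tau$. For large $\tau$ this is summable, and we conclude by the Borel--Cantelli lemma.
\end{proof}

\section{Normal form and proof of Theorem \ref{main}}\label{sec:NF}

We fix a spectrally stable $\theta$ as in Theorem \ref{dioph}, and an integer $N\ge1$.

\subsection{Removing the symmetries}
Let $\mathcal Y$ be the space of real $w$ with no component along $K_0$ in the decomposition of Lemmas \ref{zero} and \ref{diag}. We adjoin a real basis of $K_1$ to the vectors $e_\alpha$. For these two new indices we set $-\alpha=\alpha$ and $n_2=\mu_\alpha=\nu_\alpha=0$. Then $w=\sum z_\alpha e_\alpha$ on $\mathcal Y$, and $z_\alpha(Sw)=z_{-\alpha}(w)$.

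By the implicit function theorem, a datum as in Theorem \ref{main} satisfies $u_0(\cdot+y\be)+(0,b)=U+w_0$, with $w_0\in\mathcal Y$ and $\|w_0\|_s\lesssim\delta$. We write the solution as $u(t,\cdot+y(t)\be)+(0,b(t))=U+w(t)$, where $\dot y=\gamma_1(w)$ and $\dot b=\gamma_2(w)$. Then
\[
\dot w=Y(w):=X(U+w)+\gamma_1(w)\,\pa_1(U+w)+\gamma_2(w)\,(0,1).
\]
We choose $\gamma_1,\gamma_2$ so that $Y(w)\in\mathcal Y$. For small $w$ this is an invertible $2\times2$ linear system.

The field $Y$ is analytic from $H^{s+1}$ to $H^s$, and $Y(0)=0$. It is reversible and commutes with translations in $x_2$. Since $LK_1\subset K_0$, its linear part is $\dot z_\alpha=-\ii\mu_\alpha z_\alpha$. From now on $\pa_t$ denotes the derivative along $Y$ of a function of $w$, and $\pa_t^0$ the derivative along the linear part.

\subsection{The homological equation}
We consider functions $f(w;x,\xi)$, homogeneous in $\xi$, which are defined and smooth for smooth $w\in\mathcal Y$ small in some Sobolev norm. We call $f$ \emph{admissible} if it has the following two properties.
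\begin{itemize}
\item It is equivariant under translations in $x_2$.
\item For each $r$ there is $s$ such that $f$ has bounded derivatives of order $\le r$ in $(w,x,\xi)$, for $w$ small in $H^s$ and $|\xi|=1$.
\end{itemize}
We write $f=O_N$ if its Taylor terms in $w$ of degree $<N$ vanish. The admissible class is stable under $\pa_t$, under the symbolic calculus and under admissible diffeomorphisms.

A homogeneous polynomial $f$ in $w$ can be expanded in the monomials $z_{\alpha_1}\cdots z_{\alpha_r}e^{\ii j\cdot x}$. Let $[f]$ be the part with $j=0$ in which the modes are paired as $\{\alpha,-\alpha\}$, the two coordinates on $K_1$ being unrestricted. Then
\begin{equation}\label{even}
[f](Sw)=[f](w).
\end{equation}

\begin{lemma}\label{homlem}
There is $\kappa=\kappa(N)$ with the following property. Let $f$ be a homogeneous polynomial of degree $\le N+1$, equivariant in $x_2$ and continuous from $H^s$ to $C^{k+3}$. Then there is a unique equivariant $g$ such that
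\[
(\pa_t^0+m\pa_1)g=f-[f],\qquad[g]=0 .
\]
Both $g$ and $[f]$ are continuous from $H^{s+\kappa}$ to $C^k$. If $f$ does not depend on $x$, neither does $g$.
\end{lemma}

\begin{proof}
By equivariance, only those $j=An$ occur for which $n_2$ is the sum of the sectors of the $\alpha_i$. By \eqref{nu}, the operator multiplies such a monomial by
\[
-\ii\Big(\sum\mu_{\alpha_i}-mj_1\Big)=-\ii\Big(\sum\nu_{\alpha_i}-mn_1\Big).
\]
By Theorem \ref{dioph}, this vanishes only for the monomials in $[f]$, and is otherwise $\gtrsim\prod\jap{\alpha_i}^{-\tau}$ in modulus. By \eqref{basis}, the coefficient of $z_{\alpha_1}\cdots z_{\alpha_r}$ in $f$ has $C^{k+3}$ norm $\lesssim\prod\jap{\alpha_i}^{s+1}$. So the series for $g$ and $[f]$ converge absolutely in $C^k$ for $w\in H^{s+\tau+5}$.
\end{proof}

\subsection{An energy with smoothing derivative}
For $w=(\zeta,\phi)$, let now $B=B(U+w)$ and
\[
Z_\pm=\zeta\pm\ii\jap D^{1/2}(\phi-T_B\zeta),\qquad\text{so that}\qquad \|w\|_\sigma\lesssim\|Z\|_\sigma\lesssim\|w\|_{\sigma+1/2}.
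\]
A functional is called even or odd according to its behavior under $S$.

\begin{prop}\label{energy}
Given $\rho$, for all sufficiently large $\sigma$ there is an even functional $\mathcal E_0$ such that, for smooth $w\in\mathcal Y$ small in $H^\sigma$,
\[
C^{-1}\|Z\|_\sigma^2-C\|w\|_0^2\le\mathcal E_0\le C\|Z\|_\sigma^2,\qquad\pa_t\mathcal E_0=\mathsf R(w)+O(\|Z\|_\sigma^{N+2}).
\]
The functional $\mathsf R$ is odd and invariant under translations in $x_2$. It is of class $C^{N+2}$ near $0$ in $H^{\sigma-\rho}$, and it vanishes to second order at $0$.
\end{prop}

\begin{proof}
\emph{Step 1: reduction along the solution.} Let $L(w)=dX(U+w)+\gamma_1(w)\pa_1$ and $H(w)=\ii(\cG L+\pa_t\cG)\cG^{-1}$. By (F2), $H(w)$ comes from an operator of the form \eqref{good}, with
\[
\mathbf W=V-\gamma_1\be,\qquad\fa=1+\pa_tB+\mathbf W\cdot\nabla B .
\]
Its symbol is admissible. The first symmetry in \eqref{sym} now reads
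\begin{equation}\label{rev}
H_l(w;x,\xi)=\overline{H_l(Sw;-x,\xi)}.
\end{equation}
We apply the steps of Proposition \ref{red}. Step 1 is unchanged. After the diffeomorphism of Step 2 we have $\mathbf W=m\be+O_1$. Suppose that $\mathbf W=\mathbf m(w)+f+O_{r+1}$, with $\mathbf m$ independent of $x$ and $f$ homogeneous of degree $r\ge1$. By Lemma \ref{homlem} we can solve $(\pa_t^0+m\pa_1)\beta=[f]-f$. The diffeomorphism $x+\beta$ replaces $f$ by $[f]$. After finitely many steps,
\[
\mathbf W=\mathbf m(w)+O_N .
\]
Next, for admissible $f$, equation \eqref{hom} can be solved modulo $O_N$. We apply Lemma \ref{homlem} to one Taylor degree after another. The solutions $g$ and $f_{\rm av}$ are admissible polynomials. They are real if $f$ is real, and $f_{\rm av}(Sw)=f_{\rm av}(w)$ by \eqref{even}. By uniqueness, \eqref{rev} is preserved. Together with the evenness of $f_{\rm av}$, this shows that every $f_{\rm av}$ is real.

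We perform Steps 3 and 4 down to a degree $-M$, where $M=M(\rho)$ is large. For smooth $w$ this gives a finite product $\cT(w)$ which transforms $H(w)$ into
\[
H'=\Op\big(\mathsf d(w;\xi)\big)+\Op(\mathsf r)+(\text{order}\le-M).
\]
Here $\mathsf d$ is real, diagonal and independent of $x$. The symbol $\mathsf r$ is $O_N$, and its components of degrees $1$ and $1/2$ are real and diagonal.

\emph{Step 2: the symbol of the energy.} Let $\mathcal Q=\cT^*\jap D^{2\sigma}\cT$. Each factor of $\cT$ is an elliptic operator of order $0$, a composition operator, or a unitary flow of order $1/2$. So $\mathcal Q$ has an admissible symbol of order $2\sigma$, with positive definite principal part. Moreover
\[
\pa_t\mathcal Q+\ii(H^*\mathcal Q-\mathcal QH)=\ii\,\cT^*\big(H'^*\jap D^{2\sigma}-\jap D^{2\sigma}H'\big)\cT .
\]
On the right $\mathsf d$ cancels, and so do the terms of order $>2\sigma$. Modulo order $2\sigma-M$, the right side thus has a symbol $\mathsf e$ of order $2\sigma$ which is $O_N$.

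Let $\mathsf q$ be the symbol of $\mathcal Q$, truncated at order $2\sigma-M-1$. The number of derivatives of $w$ which enter $\mathsf q$ and $\mathsf e$ depends on $N$ and $M$, but not on $\sigma$.

\emph{Step 3: quantization.} Put $\mathcal E_0=\operatorname{Re}(T_{\mathsf q}Z,Z)_{L^2}$. G\aa rding's inequality gives the two bounds on $\mathcal E_0$. By Lemma \ref{para} and (F5),
\[
\ii\pa_tZ=T_{H(w)}Z+R_1(w),
\]
where the symbol of $H(w)$ is truncated, $R_1(0)=0$, and $R_1$ is of class $C^{N+2}$ from $H^{\sigma-\rho}$ to $H^{\sigma+\rho+1}$. By Step 2 and (F5),
\[
\pa_t\mathcal E_0=\operatorname{Re}(T_{\mathsf e}Z,Z)+\mathsf R(w).
\]
The first term is $O(\|w\|_\sigma^N\|Z\|_\sigma^2)$. The functional $\mathsf R$ consists of the pairings of $R_1$ with $Z$ through $T_{\mathsf q}$, and of quadratic forms in $Z$ of order at most $2\sigma-2\rho-1$. These forms depend in a bounded multilinear way on finitely many admissible symbols. So $\mathsf R$ has the stated regularity.

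Finally we replace $\mathcal E_0$ by its even part. Since $Y$ is reversible, this replaces $\mathsf R$ by its odd part.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
Take $\rho=(N+2)(\kappa+1)+2$ and $\sigma$ large. Since all $\mu_\alpha$ are real, the even quadratic form $\mathcal I(w)=\sum|z_\alpha|^2$ satisfies $\pa_t^0\mathcal I=0$. By \eqref{basis}, $\|w\|_{-3}^2\lesssim\mathcal I(w)\lesssim\|w\|_3^2$. Let $\Lambda>0$ be a constant to be chosen.

We define even, real, homogeneous polynomials $\Psi_2,\dots,\Psi_{N+1}$, invariant under translations in $x_2$, by induction. Let $\mathsf P_r$ be the Taylor term of degree $r$ of
\[
\mathsf R+\pa_t(\Lambda\mathcal I+\Psi_2+\dots+\Psi_{r-1}).
\]
It is odd, so $[\mathsf P_r]=0$ by \eqref{even}. By Lemma \ref{homlem} we can solve $\pa_t^0\Psi_r=-\mathsf P_r$, and $\Psi_r$ is even by uniqueness. Each step costs at most $\kappa+1$ derivatives, so all the $\Psi_r$ are continuous on $H^{\sigma-2}$. Hence
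\[
\mathcal E=\mathcal E_0+\Lambda\mathcal I+\Psi_2+\dots+\Psi_{N+1}\qquad\text{satisfies}\qquad|\pa_t\mathcal E|\lesssim\|Z\|_\sigma^{N+2}.
\]
The form $\Psi_2$ does not depend on $\Lambda$, and $|\Psi_2|\lesssim\|w\|_{\sigma-2}^2$. By interpolation we can therefore fix $\Lambda$ so large that $\mathcal E\simeq\|Z\|_\sigma^2$ for small $w$. Thus
\[
|\pa_t\mathcal E|\le C\,\mathcal E^{1+N/2}.
\]
Let $s=\sigma+1/2$ and suppose first that the datum is smooth. Then $\mathcal E(0)\lesssim\delta^2$. A continuity argument gives $\|w(t)\|_\sigma\lesssim\delta$ for $|t|\le C^{-1}\delta^{-N}$, as long as the solution exists. The depth and the Taylor coefficient stay close to those of $U$. By (F4), the solution exists on this whole interval.

For data in $H^s$ we approximate by smooth data, and conclude by compactness and uniqueness. Replacing $N$ by $N+1$ gives the time $\delta^{-N}$. \qed

\medskip
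The same induction applies to $\sum b_\alpha\jap\alpha^{2\sigma'}|z_\alpha|^2$, where $\sigma'=\sigma-\rho-4$, uniformly in $b_\alpha=b_{-\alpha}\in[-1,1]$. Here the corrections start at degree $3$. With $N+1$ in place of $N$, it gives the almost conservation of the actions:
\begin{equation}\label{actions}
\sum_\alpha\jap\alpha^{2\sigma'}\,\big|\,|z_\alpha(t)|^2-|z_\alpha(0)|^2\big|\lesssim\delta^3\qquad\text{for }|t|\le\delta^{-N}.
\end{equation}

\begin{thebibliography}{99}
\bibitem{ABZ} T. Alazard, N. Burq, C. Zuily, \emph{Cauchy theory for the gravity water waves system with non-localized initial data}, Ann. Inst. H. Poincar\'e C 33 (2016).
\bibitem{AM} T. Alazard, G. M\'etivier, \emph{Paralinearization of the Dirichlet to Neumann operator, and regularity of three-dimensional water waves}, Comm. Partial Differential Equations 34 (2009).
\bibitem{BBHM} P. Baldi, M. Berti, E. Haus, R. Montalto, \emph{Time quasi-periodic gravity water waves in finite depth}, Invent. Math. 214 (2018).
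\bibitem{BGMR} D. Bambusi, B. Gr\'ebert, A. Maspero, D. Robert, \emph{Growth of Sobolev norms for abstract linear Schr\"odinger equations}, J. Eur. Math. Soc. 23 (2021).
\bibitem{BD} M. Berti, J.-M. Delort, \emph{Almost global solutions of capillary-gravity water waves equations on the circle}, Springer, 2018.
\bibitem{BFP} M. Berti, R. Feola, F. Pusateri, \emph{Birkhoff normal form and long time existence for periodic gravity water waves}, Comm. Pure Appl. Math. 76 (2023).
\bibitem{BMM} M. Berti, A. Maspero, F. Murgante, \emph{Hamiltonian Birkhoff normal form for gravity-capillary water waves with constant vorticity: almost global existence}, Ann. PDE 10 (2024).
\bibitem{BMR} M. Berti, A. Maspero, A. M. Radakovic, \emph{McLean resonances and 3d spectral instability of Stokes waves}, arXiv:2607.01939.
\bibitem{BMV} M. Berti, A. Maspero, P. Ventura, \emph{Benjamin--Feir instability of Stokes waves in finite depth}, Arch. Ration. Mech. Anal. 247 (2023).
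\bibitem{BrM} T. Bridges, A. Mielke, \emph{A proof of the Benjamin--Feir instability}, Arch. Ration. Mech. Anal. 133 (1995).
\bibitem{ChS} G. Chen, Q. Su, \emph{Nonlinear modulational instability of the Stokes waves in 2D full water waves}, Comm. Math. Phys. 402 (2023).
\bibitem{CS} W. Craig, C. Sulem, \emph{Numerical simulation of gravity waves}, J. Comput. Phys. 108 (1993).
\bibitem{CNS} R. Creedon, H. Q. Nguyen, W. Strauss, \emph{Transverse instability of Stokes waves at finite depth}, arXiv:2408.07169.
\bibitem{FFM} R. Feola, L. Franzoi, R. Montalto, \emph{Long time dynamics close to large amplitude quasi-periodic traveling waves in two dimensional forced rotating fluids}, arXiv:2604.09302.
\bibitem{FMM} R. Feola, R. Montalto, F. Murgante, \emph{Quasi-resonant normal form and quadratic lifespan for 3D gravity-capillary water waves}, arXiv:2604.20968.
\bibitem{FMT} R. Feola, R. Montalto, S. Terracina, \emph{Time quasi-periodic three-dimensional traveling gravity water waves}, arXiv preprint, September 2025.
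\bibitem{HXC} B. He, H. Xiao, J. Cao, \emph{Quartic frequency shifts and polynomial lifespans for periodic deep-water gravity waves}, arXiv:2612.43530.
\bibitem{IoP} A. Ionescu, F. Pusateri, \emph{Long-time existence for multi-dimensional periodic water waves}, Geom. Funct. Anal. 29 (2019).
\bibitem{IP} G. Iooss, P. Plotnikov, \emph{Small divisor problem in the theory of three-dimensional water gravity waves}, Mem. Amer. Math. Soc. 200 (2009).
\bibitem{Ke} P. Kergin, \emph{A natural interpolation of $C^K$ functions}, J. Approx. Theory 29 (1980).
\bibitem{La} D. Lannes, \emph{The water waves problem: mathematical analysis and asymptotics}, Amer. Math. Soc., 2013.
\bibitem{LHP} M. S. Longuet-Higgins, O. M. Phillips, \emph{Phase velocity effects in tertiary wave interactions}, J. Fluid Mech. 12 (1962).
\bibitem{Me} G. M\'etivier, \emph{Para-differential calculus and applications to the Cauchy problem for nonlinear systems}, Edizioni della Normale, 2008.
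\bibitem{dP} T. de Poyferr\'e, \emph{Blow-up conditions for gravity water-waves}, arXiv:1407.6881.
\bibitem{Ru} H. R\"ussmann, \emph{Invariant tori in non-degenerate nearly integrable Hamiltonian systems}, Regul. Chaotic Dyn. 6 (2001).
\bibitem{St} D. J. Struik, \emph{D\'etermination rigoureuse des ondes irrotationnelles p\'eriodiques dans un canal \`a profondeur finie}, Math. Ann. 95 (1926).
\bibitem{Zh} F. Zheng, \emph{Long-term regularity of 3D gravity water waves}, Comm. Pure Appl. Math. 75 (2022).
\end{thebibliography}
\end{document}
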